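\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\CL}{\mathcal L}
\newcommand{\CS}{\mathcal S}
\newcommand{\CE}{\mathcal E}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Proof}{\noindent\textit{Proof.}\hspace{2mm}}
\newcommand{\Step}[1]{\smallskip\noindent\textit{Step #1.}\hspace{1mm}}
\newcommand{\qeda}{\hfill$\square$\medskip}
\title{\bf Reflectionless measures for Riesz transforms of codimension smaller than one}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle
\tableofcontents
\medskip

\noindent{\small{\bf Abstract} We consider the positive measures in $\R^N$ whose $s$-Riesz transform is constant on their support, when $N-1<s<N$. Jaye, Nazarov, Reguera and Tolsa asked for a description of these measures. We find all those which have a finite upper $s$-density at every point: up to a rigid motion and a constant factor, they are the Lebesgue measure and $(x_1)_+^{(s+1-N)/2}dx$. We also show that infinitely many other solutions, carried by unions of hyperplanes, exist when the density is allowed to be infinite.}

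\section{Introduction}

Let $N\geq2$, $N-1<s<N$ and $K(z)=z|z|^{-s-1}$. We say that a positive Radon measure $\mu$ in $\R^N$ is {\it admissible} if
\begin{equation}\label{adm}
\int\frac{d\mu(y)}{(1+|y|)^{s+1}}<\infty\quad\text{and}\quad
\iint_{B_R\times B_R}\frac{d\mu(x)d\mu(y)}{|x-y|^{s-1}}<\infty\qquad\forall R>0.
\end{equation}
This article is devoted to the equation
\begin{equation}\label{E1}
K\ast\mu=\text{constant}\qquad\text{on the support of }\mu,
\end{equation}
understood in the weak sense of \cite{JN1}, \cite{JNRT}. An admissible measure is {\it reflectionless} if
\begin{equation}\label{E2}
\iint K(x-y)\frac{f(y)\psi(x)-f(x)\psi(y)}{2}\,d\mu(x)d\mu(y)+\int(1-\psi)\,K\ast(f\mu)\,d\mu=0
\end{equation}
for all compactly supported Lipschitz functions $f,\psi$ such that $\int fd\mu=0$ and $\psi=1$ near the support of $f$.

Such measures arise as blow-up limits in the study of the $L^2(\mu)$-boundedness of Riesz transforms. Jaye and Nazarov \cite{JN1}, \cite{JN2} proved that, in our range of $s$, no nonzero measure with an $L^2$-bounded Riesz transform is reflectionless; their assumption implies $\mu(B_r(x))\leq Cr^s$ for all $x$ and all $r>0$. A second non-existence theorem, which also concerns measures growing at infinity not much faster than $r^s$, is the core of the characterization of $L^2$-boundedness by the Wolff energy obtained by Jaye, Nazarov, Reguera and Tolsa \cite{JNRT}. These authors observe that the class (\ref{adm}) does contain reflectionless measures, namely the Lebesgue measure, hyperplanes and periodic families of hyperplanes, and they leave the description of all of them as an open problem \cite[Sec.~5]{JNRT}. For the corresponding question when $s$ is an integer, see \cite[Question 4.10]{To} and \cite{CLL}.

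We solve this problem for the measures which satisfy
\begin{equation}\label{dens}
\limsup_{r\to0}\frac{\mu(B_r(x))}{r^s}<\infty\qquad\forall x\in\R^N.
\end{equation}
No uniformity in $x$ is required, and the growth at infinity is restricted only by (\ref{adm}). Condition (\ref{dens}) holds if the Riesz transform is bounded in $L^2(\mu\lfloor_B)$ for every ball $B$ (see \cite[Sec.~3]{JNRT}), or if $\mu$ has a density in $L^{N/(N-s)}_{loc}$.

\begin{theorem}\label{main}
Assume $N-1<s<N$ and let $\mu$ be an admissible measure satisfying (\ref{dens}). Then $\mu$ is reflectionless if and only if one of the following holds.\smallskip

\noindent 1- $\mu=\lambda\,dx$ for some $\lambda\geq0$.\smallskip

\noindent 2- $\mu=\lambda\,(x\cdot e-h)_+^{\frac{s+1-N}{2}}dx$ for some $\lambda>0$, $h\in\R$ and $e\in S^{N-1}$.
\end{theorem}

In particular a nonzero reflectionless measure satisfying (\ref{dens}) grows at least like $r^N$, and not merely faster than $r^s$. The second family is absent from the list in \cite{JNRT}. It is the Riesz measure of the half-space solution of the fractional obstacle problem \cite{CSS}. In that problem the potential takes a single value on the support and is larger elsewhere, which makes global solutions convex. Neither property is contained in (\ref{E1}).

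We do not classify the reflectionless measures which have points of infinite density. The next result shows that they too go beyond the known list. We write $x=(x',x'')\in\R^2\times\R^{N-2}$.

\begin{theorem}\label{stars}
Assume $N-1<s<N$ and $n\geq2$. Let $\Gamma_n$ be the union of $n$ hyperplanes containing $\{x'=0\}$, two consecutive ones making the angle $\pi/n$. Then there exists $\gamma\in(0,s+2-N)$ such that $|x'|^\gamma\,\mathcal H^{N-1}\lfloor_{\Gamma_n}$ is reflectionless.
\end{theorem}

The proof of Theorem \ref{main} has two parts. We first show that the Riesz transform of $\mu$ is continuous. Here we combine the maximum principle, as in \cite{ENV}, \cite{JN2}, with a version of the collapse lemma of \cite{JN1}. We then show that this vector field has a fixed direction. As in the no-sign obstacle problem \cite{CKS}, this is done by applying a two-phase monotonicity formula to its components. The formula has to hold, with the sharp exponent, for the weight $t^{s-N}$, which is not log-concave. We establish it in Section 3 by an elementary Hilbert space argument.

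\section{Riesz transforms and regularized potentials}

\subsection{Regularized potentials}

Throughout the paper we set
$$b=s-N\in(-1,0),\qquad a=\frac{1-b}{2}\in\Big(\frac12,1\Big),$$
and $C$ denotes positive constants depending only on $N$ and $s$. Points of $\R^{N+1}$ are written $X=(x,t)$, we identify $\R^N$ with $\{t=0\}$, and $B_r(x)$ is an open ball of $\R^N$. We shall use the extension operator of Caffarelli and Silvestre \cite{CS},
$$\CL=\Delta_x+\partial_t^2+\frac bt\,\partial_t=|t|^{-b}\dv\big(|t|^b\nabla\,\cdot\,\big),$$
which annihilates $|X|^{1-s}$. Let $\mu$ be admissible, with support $\Sigma$, and $K_t(z)=z(|z|^2+t^2)^{-\frac{s+1}2}$. Given $c\in\R^N$, we define
\begin{equation}\label{FP}
F(x,t)=c+\int\big(K_t(x-y)-K_1(-y)\big)d\mu(y),\qquad
P(x,t)=\int\frac{t\,d\mu(y)}{(|x-y|^2+t^2)^{\frac{s+1}2}},
\end{equation}
the first for $X\notin\Sigma$ and the second for $t>0$. The field $F$ is smooth in $\R^{N+1}\setminus\Sigma$ and even in $t$. Differentiating the kernels we obtain, for $t>0$,
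\begin{equation}\label{CR}
\CL F=0,\qquad\partial_iF_j=\partial_jF_i,\qquad\partial_tF=\nabla_xP,\qquad\dv_xF=-t^{-b}\partial_t(t^bP),
\end{equation}
and, for $x\notin\Sigma$,
\begin{equation}\label{div}
\dv_xF(x,0)=-(1+b)\int|x-y|^{-s-1}d\mu(y).
\end{equation}
The kernel of $t^bP$ is a multiple of an approximate identity. Hence, for some $c_0>0$,
\begin{equation}\label{trace}
t^bP(\cdot,t)\to c_0\mu\qquad\text{in }\mathcal D'(\R^N)\text{ as }t\to0.
\end{equation}
The following inequalities are immediate from (\ref{FP}):
\begin{gather}
|\nabla F(X)|\leq C\int|X-y|^{-s-1}d\mu(y),\quad\text{so that}\quad|\nabla F|\leq CP/t\ \text{ if }t>0,\label{grad}\\
C^{-1}t^{-s}\mu(B_t(x))\leq P(x,t)\leq t^{-s}\mu(B_h(x))+C\frac th\,P(x,h)\qquad\text{if }0<t\leq h,\label{split}\\
P(x_1,t_1)\leq C_\kappa P(x,t)\qquad\text{if }\kappa t\leq t_1\leq t/\kappa\ \text{ and }\ |x_1-x|\leq t/\kappa.\label{harn}
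\end{gather}
By a dyadic decomposition, (\ref{dens}) means that $\sup_{0<t\leq1}P(x,t)<\infty$ for every $x$.

\subsection{The weak formulation}

\begin{lemma}\label{weak}
An admissible measure $\mu$ is reflectionless if and only if $c$ can be chosen in (\ref{FP}) so that $\int fF(\cdot,t)d\mu\to0$ as $t\to0$, for every compactly supported Lipschitz function $f$. With this choice there holds
\begin{equation}\label{test}
\Big|\int fF(\cdot,t)\,d\mu\Big|\leq C\Lip(f)\int_{\{f\neq0\}}\int_0^tP(x,\tau)\,d\tau\,d\mu(x)\qquad\forall t>0.
\end{equation}
\end{lemma}

\Proof Put $D_t=K-K_t$ and
$$e_t(f)=\frac12\iint\big(f(y)-f(x)\big)D_t(x-y)\,d\mu(x)d\mu(y).$$
Since
$$|z||D_t(z)|\leq(s+1)\int_0^t\frac{\tau\,d\tau}{(|z|^2+\tau^2)^{\frac{s+1}2}}\leq C\min\{|z|^{1-s},t^2|z|^{-s-1}\},$$
the integral converges absolutely by (\ref{adm}), it tends to $0$ with $t$, and it is bounded by the right-hand side of (\ref{test}). As $K_t-K_{t'}$ is odd, the quantity
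$$\ell(f)=\int fF(\cdot,t)d\mu-e_t(f)$$
does not depend on $t$. Suppose $\int fd\mu=0$ and write $K=K_t+D_t$ in the left-hand side of (\ref{E2}). By Fubini's theorem $K_t$ contributes $-\int fF(\cdot,t)d\mu$, while $D_t$ contributes $e_t(f)$. Thus $\mu$ is reflectionless if and only if $\ell$ vanishes on functions of mean zero, that is $\ell(f)=c'\int fd\mu$ for some $c'\in\R^N$. Replacing $c$ by $c-c'$ we get $\ell=0$, and both assertions follow.\qeda

For a reflectionless measure, $F$ is always normalized in this way. If $\lambda,r>0$, the measure $\lambda r^{-s}\mu(x_0+r\,\cdot)$ is again reflectionless, and its potentials are $\lambda F(x_0+rx,rt)$ and $\lambda P(x_0+rx,rt)$.

\subsection{A vanishing estimate}

The next statement is a variant of the collapse lemma of Jaye and Nazarov \cite{JN1}.

\begin{lemma}\label{collapse}
For any $\Lambda>0$ there exists $\epsilon(\Lambda)\in(0,1)$ with the following property. If $\mu$ is reflectionless and
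$$P\leq\Lambda\ \text{ in }B_2\times(0,1],\qquad P(0,1)\leq\epsilon(\Lambda),\qquad|F(0,1)|\geq1,$$
then $\mu(B_1)=0$.
\end{lemma}

\Proof Let $V=F\cdot e$, where the unit vector $e$ is such that $V(0,1)\geq1$. For $\kappa\in(0,\frac12)$, to be fixed before $\epsilon$, set
$$R_i=1+2^{-i},\qquad t_i=\kappa4^{-i},\qquad m_i=\mu(B_{R_i}),\qquad A=2\cdot4^s.$$
Note that $m_0\leq C\epsilon$. We prove by induction that
\begin{equation}\label{ind}
m_i\leq A^{-i}m_0\qquad\text{and}\qquad V(\cdot,t_i)\geq\tfrac12+2^{-i-2}\ \text{ in }B_{R_i}.
\end{equation}
By (\ref{grad}) and (\ref{harn}), $|\nabla F|\leq C_\kappa\epsilon$ in $B_2\times[\kappa,1]$. This gives the case $i=0$ if $\epsilon$ is small with respect to $\kappa$.

Assume (\ref{ind}) at the rank $i$. We use (\ref{test}) with $0\leq f\leq1$, $f=1$ in $B_{R_{i+1}}$, $f=0$ outside $B_{R_i}$ and $\Lip(f)=2^{i+1}$, and we find
$$m_{i+1}\leq C\Lambda2^it_im_i\leq C\Lambda\kappa\,m_i.$$
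Next let $x\in B_{R_{i+1}}$ and $t_{i+1}\leq t\leq t_i$. Taking $h=2^{-i-1}$ in (\ref{split}) we have
$$P(x,t)\leq t_{i+1}^{-s}m_i+C\Lambda2^it_i\leq C(\kappa^{-s}\epsilon+\Lambda\kappa)2^{-i}.$$
By (\ref{grad}) the same bound holds for $|V(x,t_{i+1})-V(x,t_i)|$. If $\kappa$ and then $\epsilon$ are small enough, independently of $i$, we obtain (\ref{ind}) at the rank $i+1$. Therefore $\mu(B_1)\leq\lim m_i=0$.\qeda

\section{Solutions of the degenerate equation}

\subsection{Classical results}

By a {\it solution} in an open set we mean a smooth function, even in $t$, such that $\CL V=0$ for $t\neq0$. Since $t^b\partial_tV=O(t^{1+b})$ near $t=0$, integrations by parts against the weight $|t|^b$ produce no term on this hyperplane. We shall need three standard facts.\smallskip

\noindent(A) {\it If $V$ is a solution in an open set containing $\{t\neq0\}$ and attains there its maximum or its minimum, then $V$ is constant in $\{t\neq0\}$.} At a point where $t\neq0$ this is Hopf's principle. At a point of $\{t=0\}$, $V$ equals its mean with weight $|t|^b$ on small spheres, by the divergence theorem, and we are back to the first case.\smallskip

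\noindent(B) {\it If $V$ is a solution in $\{t>0\}$, then $t|\nabla V(X)|\leq C\sup\{|V(Y)|:|Y-X|<t/2\}$.} This is the usual interior estimate, after scaling.\smallskip

\noindent(C) {\it Let $Q_r=B_r\times(-r,r)$ and let $E\subset\R^N$ be closed. If $V$ is continuous in $Q_4$, vanishes on $E\cap Q_4$ and is a solution in $Q_4\setminus E$, then}
$$\sup_{Q_3}|V|\leq C\int_{Q_4}|V|\,|t|^b\,dX.$$
Indeed, if $\phi\geq0$ is smooth, convex and zero near $0$, then $\phi(V)$ is a smooth subsolution in the whole of $Q_4$. The local boundedness theorem for $A_2$ weights \cite{FKS} applies to it, and we let $\phi(y)\to|y|$.

\subsection{A two-phase inequality}

For $\tau>0$ we consider in $\R^N\times(0,\infty)$ the probability measure
$$d\omega_\tau=g_\tau\,t^b\,dX,\qquad g_\tau=c_1\tau^{-\frac{s+1}2}e^{-\frac{|X|^2}{2\tau}},$$
and we note that $\partial_\tau g_\tau=\frac12\CL g_\tau$. We denote by $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ the norm and scalar product of $L^2(\omega_1)$, and we put $\CE(f)=\int|\nabla f|^2d\omega_1$. For the unweighted Gaussian measure, the inequality below is the form given by Beckner, Kenig and Pipher \cite{BKP} to the Friedland--Hayman inequality \cite{FH}. Our proof uses no symmetrization.

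\begin{lemma}\label{twisted}
Let $f$ be continuous with polynomial growth in $\{t\geq0\}$ and locally Lipschitz in $\{t>0\}$. If $\|f_+\|=\|f_-\|$, then $\CE(f)\geq\|f\|^2$.
\end{lemma}

\Proof We may assume $\CE(f)<\infty$ and $f\neq0$.

\Step{1} The products of Hermite polynomials of degree $k$ in $x$ and Laguerre polynomials $L_n^{((b-1)/2)}(t^2/2)$ form an orthogonal basis of $L^2(\omega_1)$. They are eigenfunctions of $-\CL+X\cdot\nabla$, with eigenvalues $k+2n$. If $\varphi$ is one of them, with eigenvalue $\nu$, an integration by parts gives $\int\nabla f\cdot\nabla\varphi\,d\omega_1=\nu\langle f,\varphi\rangle$. We write the orthogonal decomposition
$$f=m+l+g,$$
where $m$ is constant, $l$ is a linear function of $x$, and $g$ is orthogonal to the affine functions of $x$. Bessel's inequality for the gradients yields
\begin{equation}\label{bessel}
\CE(f)\geq\|l\|^2+2\|g\|^2.
\end{equation}

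\Step{2} Let $h\geq0$ with $\|h\|=1$. We decompose it in the same way, $h=p+q\,\xi+\tilde h$, with $\xi=x\cdot e$, $|e|=1$ and $q\geq0$, and we set $r=\|\tilde h\|$. Thus $p>0$ and $p^2+q^2+r^2=1$. We claim that
\begin{equation}\label{pqr}
(r-p)_+^2+2q^2\leq1.
\end{equation}
The functions $|\xi|$ and $\xi^2$ are orthogonal to all linear functions of $x$. The first one has mean $\alpha=\sqrt{2/\pi}$ and standard deviation $\beta=\sqrt{1-2/\pi}$. The second one has mean $1$ and standard deviation $\sqrt2$. Since $h\geq0$,
\begin{equation}\label{two}
q\leq\langle h,|\xi|\rangle\leq\alpha p+\beta r,\qquad q^2\leq\langle h,1\rangle\langle h,\xi^2\rangle\leq p(p+\sqrt2\,r).
\end{equation}
As $\alpha^2+\beta^2=1$, the first inequality implies $q^2\leq p^2+r^2=1-q^2$. This is (\ref{pqr}) when $r\leq p$.

When $\rho=r/p>1$, (\ref{pqr}) reads $q^2\leq2pr$. If $\rho\geq\frac74$, then $1+\sqrt2\rho\leq2\rho$ and we use the second inequality in (\ref{two}). If $1<\rho\leq\frac74$ we use the first one, and it suffices to check that the convex function $(\alpha+\beta\rho)^2-2\rho$ is nonpositive at the two endpoints. At $\rho=1$ we have $(\alpha+\beta)^2\leq2$. At $\rho=\frac74$, since $\alpha<0.8$ and $\beta<0.61$, we have $(\alpha+\beta\rho)^2<1.87^2<3.5$.

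\Step{3} Suppose $\CE(f)<\|f\|^2$. Then $|m|>\|g\|$ by (\ref{bessel}), and changing $f$ into $-f$ if necessary, $m>\|g\|$. We apply Step 2 to $h=f_-/\|f_-\|$:
$$\|f_-\|=-\langle f,h\rangle\leq-mp+q\|l\|+r\|g\|\leq(r-p)_+\|g\|+q\|l\|\leq\Big(\|g\|^2+\frac12\|l\|^2\Big)^{\frac12}.$$
Hence $2\|f_-\|^2<m^2+\|l\|^2+\|g\|^2=\|f\|^2$, which contradicts $\|f_+\|=\|f_-\|$.\qeda

\subsection{Applications}

If $E\subset\R^N$ is closed, we denote by $\CS(E)$ the space of continuous functions $V$ in $\R^{N+1}$ which vanish on $E$, are solutions in $\R^{N+1}\setminus E$, and satisfy $V(X)=o(|X|)$ at infinity. The following argument is modelled on the monotonicity formula of Alt, Caffarelli and Friedman \cite{ACF}, in the Gaussian version of \cite{Ca}.

\begin{proposition}\label{sign}
No element of $\CS(E)$ changes sign.
\end{proposition}

\Proof Let $V\in\CS(E)$ and $H_\pm(\tau)=\int V_\pm^2\,d\omega_\tau$. Let $\phi$ be smooth, zero on some interval $(-\infty,\epsilon]$ with $\epsilon>0$, and such that $0\leq\phi''\leq2$. Then $\phi(V)$ is smooth in $\R^{N+1}$ and $\CL\phi(V)=\phi''(V)|\nabla V|^2$. We multiply by $g_\tau t^b$ and by a radial cut-off function, integrate by parts twice, and let the cut-off increase to $1$. This gives
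$$\int\phi''(V)|\nabla V|^2d\omega_\tau=2\int\phi(V)\,\partial_\tau g_\tau\,t^b\,dX.$$
Letting $\phi''$ increase to $2\chi_{(0,\infty)}$, and doing the same with $-V$, we obtain
$$H_\pm'(\tau)=\int|\nabla V_\pm|^2d\omega_\tau.$$
If $V$ changes sign, both $H_+$ and $H_-$ are positive. Lemma \ref{twisted}, applied to
$$f(X)=\frac{V_+(\sqrt\tau X)}{\sqrt{H_+(\tau)}}-\frac{V_-(\sqrt\tau X)}{\sqrt{H_-(\tau)}},$$
shows that $\tau\big(\ln(H_+H_-)\big)'\geq2$. Thus $\tau^{-2}H_+H_-$ is positive and nondecreasing. This is impossible, because $V=o(|X|)$ implies $H_\pm(\tau)=o(\tau)$ as $\tau\to\infty$.\qeda

\begin{corollary}\label{dim}
The dimension of $\CS(E)$ is at most one, and a nonzero element of $\CS(E)$ does not vanish outside $E$. Furthermore $\CS(\R^N)=\{0\}$.
\end{corollary}

\Proof By Proposition \ref{sign} and (A), an element of $\CS(E)$ which vanishes at one point outside $E$ is identically zero. Hence evaluation at $(0,1)$ is injective on $\CS(E)$. For the last assertion let $V\in\CS(\R^N)$, $k=N/(1+b)$ and
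$$\psi_R(x,t)=(k+1)\Big(\frac tR\Big)^{2a}+\frac{|x|^2-kt^2}{R^2}.$$
Then $\CL\psi_R=0$ and $\psi_R\geq0$ in $B_R\times(0,R)$, and $\psi_R\geq1$ on the top and on the lateral boundary of this cylinder. By the maximum principle $|V|\leq o(R)\,\psi_R$ in the cylinder. At a fixed point $\psi_R=O(R^{-2a})$, with $2a>1$, so that $V=0$.\qeda

\section{Reflectionless measures}

\subsection{The general case}

In this subsection $\mu$ is any reflectionless measure. We denote by $\Omega$ the open set of points of $\R^N$ which have a neighborhood $B$ such that $P$ is bounded in $B\times(0,1]$.

\begin{proposition}\label{cont}
If $x_0\in\Sigma\cap\Omega$, then $F(X)\to0$ when $X\to x_0$, $X\notin\Sigma$.
\end{proposition}

\Proof There exists $\Lambda$ such that $P\leq\Lambda$ near $x_0$, for $0<t\leq1$.

\Step{1} We claim that $F$ is bounded near $x_0$. Let $y\in\Sigma$ be close to $x_0$ and let $r$ be small. If $|F(y,r)|>\Lambda/\epsilon(1)$, we rescale around $y$ with $\lambda=|F(y,r)|^{-1}$, and Lemma \ref{collapse} gives $\mu(B_r(y))=0$, which is absurd. Hence $|F(y,r)|\leq C\Lambda$.

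Now let $X=(x,t)\notin\Sigma$ be close to $x_0$, with $t\geq0$, and let $y\in\Sigma$ satisfy $|X-y|=r:=\dist(X,\Sigma)$. The broken line joining $X$, $(x,r)$ and $(y,r)$ has length at most $2r$ and stays at distance at least $r$ from $\Sigma$. By (\ref{grad}), $|\nabla F|\leq CP(y,r)/r$ along this line. Therefore $|F(X)|\leq C\Lambda$.

\Step{2} Let $V=F\cdot e$ with $|e|=1$, and $M=\limsup_{X\to x_0}V(X)$. It is enough to prove that $M\leq0$ for every $e$. Assume $M>0$ and choose $X_j\to x_0$ with $V(X_j)\to M$. Let $y_j\in\Sigma$ be a nearest point to $X_j$ and $r_j=|X_j-y_j|$. We set $\mu_j=r_j^{-s}\mu(y_j+r_j\,\cdot)$ and we denote by $V_j$, $P_j$ the corresponding potentials. On any bounded set, $P_j\leq\Lambda$ and $|V_j|\leq C\Lambda$ for $j$ large.

Up to a subsequence, $(X_j-y_j)/r_j$ converges to a unit vector $Z$. Every compact subset of
$$\mathcal O=\{t\neq0\}\cup\{|X-Z|<1\}$$
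remains at a positive distance from the support of $\mu_j$, uniformly for $j$ large. On such a set the derivatives of $V_j$ of any given order are bounded by a multiple of $P_j(0,1)$. Hence a subsequence converges in $C^\infty_{loc}(\mathcal O)$ to a solution $V_\infty\leq M$ such that $V_\infty(Z)=M$. By (A), $V_\infty=M$ in $\{t>0\}$.

Let $f\geq0$ be Lipschitz with compact support. From (\ref{test}) and (\ref{split}),
$$M\limsup_{j\to\infty}\int fd\mu_j\leq C_f\Lambda^2t\qquad\forall t>0,$$
so that $\mu_j(B_R)\to0$ for every $R$. Using (\ref{split}) with $h=R$, we infer $\limsup P_j(0,1)\leq C\Lambda/R$ for all $R\geq1$, that is $P_j(0,1)\to0$. Since $V_j(0,1)\to M$, Lemma \ref{collapse} applies to $2M^{-1}\mu_j$ for $j$ large and gives $\mu_j(B_1)=0$. But $0$ belongs to the support of $\mu_j$, a contradiction.\qeda

From now on we extend $F$ by $0$ on $\Sigma\cap\Omega$. The constants in the next estimates do not depend on the local bounds of $P$.

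\begin{proposition}\label{apriori}
If $B_{4r}(x)\subset\Omega$, there holds
\begin{equation}\label{supF}
|F|\leq C\big(|F(x,r)|+P(x,r)\big)\qquad\text{in }B_{3r}(x)\times(-3r,3r),
\end{equation}
and
\begin{equation}\label{supP}
P(x,t)\leq CP(x,r)\qquad\forall t\in(0,r].
\end{equation}
\end{proposition}

\Proof By scaling we assume that the ball is $B_4$, and we put $m=|F(0,1)|+P(0,1)$. For $(x,t)\in Q_4$,
$$|F(x,t)-F(0,1)|\leq\int_{B_8}\big(|x-y|^{-s}+1\big)d\mu(y)+C\int_{\R^N\setminus B_8}|y|^{-s-1}d\mu(y).$$
Since $s<N$ and $b>-1$, this implies $\int_{Q_4}|F||t|^bdX\leq Cm$. Then (\ref{supF}) follows from Proposition \ref{cont} and (C).

By (B) we have $|\dv_xF|\leq Cm/t$ in $B_2\times(0,1]$. In this set the last identity of (\ref{CR}), together with $b<0$, gives
$$P(x,t)=t^{-b}P(x,1)+t^{-b}\int_t^1\tau^b\dv_xF(x,\tau)\,d\tau\leq C_1m,$$
with $C_1=C_1(N,s)$. Let $\epsilon=\epsilon(2C_1)$. If $P(0,1)\geq\epsilon m/2$, then (\ref{supP}) is proved. If not, $|F(0,1)|\geq m/2$ and Lemma \ref{collapse} applies to $2m^{-1}\mu$. Thus $\mu(B_1)=0$, and (\ref{supP}) follows from (\ref{split}) with $h=1$.\qeda

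\begin{theorem}\label{general}
If $\mu$ is reflectionless and satisfies (\ref{dens}), then $\Omega=\R^N$ and every component of $F$ belongs to $\CS(\Sigma)$.
\end{theorem}

\Proof Suppose that the closed set $S=\R^N\setminus\Omega$ is not empty. The sets
$$E_n=\Big\{x:\sup_{0<t\leq1}P(x,t)\leq n\Big\}$$
are closed and cover $\R^N$. By Baire's theorem there exist $x_0\in S$, $\rho\in(0,1)$ and $n$ such that $S\cap B_\rho(x_0)\subset E_n$. Let $x\in B_{\rho/2}(x_0)$ and $\delta=\dist(x,S)$. A nearest point of $S$ to $x$ belongs to $E_n$, so that $P(x,t)\leq Cn$ for $\delta/4\leq t\leq1$ by (\ref{harn}). If $\delta>0$, then $B_\delta(x)\subset\Omega$, and (\ref{supP}) extends this bound to $t<\delta/4$. Therefore $x_0\in\Omega$, a contradiction.

By Proposition \ref{cont}, $F$ is continuous in $\R^{N+1}$ and vanishes on $\Sigma$. From (\ref{adm}) and dominated convergence, $P(0,R)=o(R)$ as $R\to\infty$. Hence $F(0,R)=o(R)$ by (\ref{grad}), and (\ref{supF}) yields $F(X)=o(|X|)$.\qeda

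\subsection{Proofs of Theorem \ref{main} and Theorem \ref{stars}}

\noindent{\it Proof of Theorem \ref{main}.} {\bf 1}- Let $\mu\neq0$ be reflectionless and satisfy (\ref{dens}). If $F=0$, then $\nabla_xP=0$ by (\ref{CR}), and $\mu$ is a multiple of the Lebesgue measure by (\ref{trace}).

Assume $F\not\equiv0$. By Theorem \ref{general} and Corollary \ref{dim}, $\Sigma\neq\R^N$ and, after a rotation, $F=Ve_1$ with $V\in\CS(\Sigma)$ and $V>0$ outside $\Sigma$. For $j\geq2$ we have $\partial_jV=\partial_1F_j=0$. Thus $V$ depends only on $(x_1,t)$, and
$$\Sigma=\{x:V(x,0)=0\}=\Sigma_1\times\R^{N-1}.$$
By (\ref{div}), the positive function $V(\cdot,0)$ is decreasing on each component of $\R\setminus\Sigma_1$. It vanishes at the finite endpoints, hence no component has a finite left endpoint. After a translation, $\Sigma_1=[0,\infty)$.

Set $\varrho=(x_1^2+t^2)^{1/2}$ and $w=\varrho-x_1$. Then $|\nabla w|^2=2w/\varrho$ and $\CL w=(1+b)/\varrho$. Since $2a=1-b$, it follows that $\CL w^a=0$, and $w^a\in\CS(\Sigma)$. By Corollary \ref{dim}, $V=\lambda w^a$ for some $\lambda>0$. As $w=t^2/(\varrho+x_1)$,
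$$t^b\partial_tV=\lambda a\,\frac{(\varrho+x_1)^{1-a}}{\varrho}\longrightarrow\lambda a\,2^{1-a}x_1^{-a}\chi_{\{x_1>0\}}\qquad\text{as }t\to0.$$
The convergence is dominated by $C\lambda|x_1|^{-a}$, which is locally integrable. From (\ref{CR}) and (\ref{trace}) we deduce that $\nabla\mu$ is a positive multiple of $x_1^{-a}\chi_{\{x_1>0\}}e_1$. Since $\mu$ vanishes in $\{x_1<0\}$, it is a multiple of $(x_1)_+^{1-a}dx$, and $1-a=\frac{s+1-N}2$.\smallskip

\noindent{\bf 2}- Conversely, for the Lebesgue measure $F$ is constant, and Lemma \ref{weak} applies. Let $\mu=g\,dx$ with $g=(x_1)_+^\sigma$ and $\sigma=\frac{s+1-N}{2}\in(0,\frac12)$. This measure is admissible. Its density is locally bounded, so that $F(\cdot,t)$ converges locally uniformly to a continuous field $F(\cdot,0)$.

By translation invariance and (\ref{CR}), $F_2,\dots,F_N$ are constant and $F_1$ depends only on $(x_1,t)$. Since $\int\dv K_t\,dz=0$,
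$$\partial_1F_1(x,t)=\int\dv K_t(x-y)\big(g(y)-g(x)\big)dy\longrightarrow(1+b)\int\frac{g(x)-g(y)}{|x-y|^{N+2\sigma}}\,dy$$
as $t\to0$, locally uniformly in $\{x_1>0\}$. The last integral is zero, by the classical identity $(-\Delta)^\sigma(x_1)_+^\sigma=0$ in $\{x_1>0\}$, see \cite[Prop.~3.1]{RS}. Hence $F(\cdot,0)$ is constant on the support of $\mu$, and we conclude by Lemma \ref{weak}.\qeda

\noindent{\it Proof of Theorem \ref{stars}.} The measure is admissible for $0\leq\gamma<s+2-N$. The integral of $K_t(z)$ with respect to $z''$ is a positive multiple of the planar kernel of exponent $s+2-N$. In view of Lemma \ref{weak}, it is therefore sufficient to treat the case $N=2$, $1<s<2$.

Let $\theta_1,\dots,\theta_{2n}$ be the unit vectors of $\Gamma_n$. For $0\leq\gamma<s$ and $t\geq0$ we set
$$u_t(x)=\int_0^\infty\sum_{j=1}^{2n}\Big(\big(|x-\rho\theta_j|^2+t^2\big)^{\frac{1-s}2}-\rho^{1-s}\Big)\rho^\gamma\,d\rho.$$
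Since $\sum\theta_j=0$, the sum is $O(\rho^{-s-1})$ at infinity and the integral converges. We may take $F=-(s-1)^{-1}\nabla_xu_t$ in (\ref{FP}). By symmetry and homogeneity,
$$u_0(x)=\Phi(\gamma)|x|^{\gamma+2-s}\quad\text{on }\Gamma_n,\qquad\text{where }\Phi(\gamma)=u_0(\theta_1),$$
and $\Phi$ is continuous on $[0,s)$. If $h_1,\dots,h_n$ are the distances from $\theta_1$ to the $n$ lines, then
$$\Phi(0)=\sum_{k=1}^n\int_\R\Big((h_k^2+\rho^2)^{\frac{1-s}2}-|\rho|^{1-s}\Big)d\rho<0.$$
On the other hand $\sum_j(\theta_1\cdot\theta_j)^2=n$, and Taylor's formula gives, as $\rho\to\infty$,
$$\sum_{j=1}^{2n}\big(|\theta_1-\rho\theta_j|^{1-s}-\rho^{1-s}\big)=\frac{n(s-1)^2}{2}\rho^{-s-1}+O(\rho^{-s-2}).$$
Thus $\Phi(\gamma)\to+\infty$ when $\gamma\to s$, and $\Phi(\gamma)=0$ for some $\gamma\in(0,s)$.

For this value $u_0=0$ on $\Gamma_n$. Moreover $u_t\to u_0$ locally uniformly, because
$$|u_t(x)-u_0(x)|\leq C\int\min\{|x-y|^{1-s},t^2|x-y|^{-s-1}\}\,d\mu(y)=O(t^{2-s}).$$
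Each line $\R\theta_j$ is an axis of symmetry of $u_t$, so that $\nabla u_t$ is tangent to it. If $f$ is Lipschitz with compact support, $\rho\mapsto f(\rho\theta_j)|\rho|^\gamma$ is absolutely continuous and
$$\int_\R f(\rho\theta_j)\nabla u_t(\rho\theta_j)|\rho|^\gamma d\rho=-\theta_j\int_\R u_t(\rho\theta_j)\big(f(\rho\theta_j)|\rho|^\gamma\big)'d\rho\longrightarrow0.$$
The result follows from Lemma \ref{weak}.\qeda

\begin{thebibliography}{99}

\bibitem{ACF} H. W. Alt, L. A. Caffarelli, A. Friedman: {\em Variational problems with two phases and their free boundaries}, {\bf Trans. Amer. Math. Soc. 282}, 431-461 (1984).

\bibitem{BKP} W. Beckner, C. Kenig, J. Pipher: {\em A convexity property of eigenvalues, with applications}, unpublished manuscript.

\bibitem{Ca} L. A. Caffarelli: {\em A monotonicity formula for heat functions in disjoint domains}, in Boundary Value Problems for Partial Differential Equations and Applications, 53-60, Masson, Paris (1993).

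\bibitem{CKS} L. A. Caffarelli, L. Karp, H. Shahgholian: {\em Regularity of a free boundary with application to the Pompeiu problem}, {\bf Ann. Math. 151}, 269-292 (2000).

\bibitem{CSS} L. A. Caffarelli, S. Salsa, L. Silvestre: {\em Regularity estimates for the solution and the free boundary of the obstacle problem for the fractional Laplacian}, {\bf Invent. Math. 171}, 425-461 (2008).

\bibitem{CS} L. A. Caffarelli, L. Silvestre: {\em An extension problem related to the fractional Laplacian}, {\bf Comm. Partial Differential Equations 32}, 1245-1260 (2007).

\bibitem{CLL} L. Chen, H. Liu, H. Liu: {\em Rigidity of reflectionless Riesz measures and Sobolev estimates for Riesz transforms on Lipschitz graphs}, arXiv:2609.32179 (2026).

\bibitem{ENV} V. Eiderman, F. Nazarov, A. Volberg: {\em The $s$-Riesz transform of an $s$-dimensional measure in $\R^2$ is unbounded for $1<s<2$}, {\bf J. Anal. Math. 122}, 1-23 (2014).

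\bibitem{FKS} E. B. Fabes, C. E. Kenig, R. P. Serapioni: {\em The local regularity of solutions of degenerate elliptic equations}, {\bf Comm. Partial Differential Equations 7}, 77-116 (1982).

\bibitem{FH} S. Friedland, W. K. Hayman: {\em Eigenvalue inequalities for the Dirichlet problem on spheres and the growth of subharmonic functions}, {\bf Comment. Math. Helv. 51}, 133-161 (1976).

\bibitem{JN1} B. Jaye, F. Nazarov: {\em Reflectionless measures for Calder\'on-Zygmund operators I: general theory}, {\bf J. Anal. Math. 135}, 599-638 (2018).

\bibitem{JN2} B. Jaye, F. Nazarov: {\em Reflectionless measures for Calder\'on-Zygmund operators II: Wolff potentials and rectifiability}, {\bf J. Eur. Math. Soc. 21}, 549-583 (2019).

\bibitem{JNRT} B. Jaye, F. Nazarov, M. C. Reguera, X. Tolsa: {\em The Riesz transform of codimension smaller than one and the Wolff energy}, {\bf Mem. Amer. Math. Soc. 266} (2020); arXiv:1602.02821.

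\bibitem{RS} X. Ros-Oton, J. Serra: {\em The Dirichlet problem for the fractional Laplacian: regularity up to the boundary}, {\bf J. Math. Pures Appl. 101}, 275-302 (2014).

\bibitem{To} X. Tolsa: {\em Interactions between quantitative rectifiability, singular integrals, and boundary value problems for harmonic functions}, arXiv:2607.16457 (2026).

\end{thebibliography}
\end{document}
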